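# Optimal adjacency labels for factorial graph classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every hereditary class with $2^{O(n\log n)}$ graphs on $n$ vertices has adjacency labels of $O(\sqrt n\log n)$ bits, and that some such class requires $\Omega(\sqrt n\log n)$ bits. This answers questions of Alon and of Hatami and Hatami. The previous bounds were $O(n^{1-1/d}\log n)$, with $d$ depending on the class, and $\Omega(n^{1/2-\delta})$. More generally, for speed $2^{O(g(n))}$ in the range between factorial and $2^{n^{2-\delta}}$, the worst-case label size is $\Theta(g(\sqrt n))$, under a mild regularity assumption on $g$. The results extend to uniform hypergraphs.

## 1. Introduction

Logarithms are binary. A class $\mathcal X$ of graphs is *hereditary* if it is closed under isomorphism and under taking induced subgraphs. Let $\mathcal X_n$ be the set of its members with vertex set $[n]$. The function $|\mathcal X_n|$ is the *speed* of $\mathcal X$. We call $\mathcal X$ *factorial* if $|\mathcal X_n|\le 2^{O(n\log n)}$.

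Let $\ell_{\mathcal X}(n)$ be the least $L$ for which there is a *decoder* $D:\{0,1\}^L\times\{0,1\}^L\to\{0,1\}$ with the following property: every $G\in\mathcal X_n$ has a labeling $\lambda:[n]\to\{0,1\}^L$ such that $uv\in E(G)$ if and only if $D(\lambda(u),\lambda(v))=1$. As in [1, 9], we place no restriction on running time. Adding $O(\log n)$ bits makes the labels distinct and the decoder independent of $n$. Distinct $L$-bit labels are equivalent to an induced-universal graph on $2^L$ vertices [10].

### Previous results

The Implicit Graph Conjecture, which goes back to Kannan, Naor and Rudich [10], asserted that $\ell_{\mathcal X}(n)=O(\log n)$ for every hereditary factorial class.

- Hatami and Hatami [9] refuted it. For every $\delta>0$ they found a hereditary factorial class that needs $\Omega(n^{1/2-\delta})$ bits. They asked whether the exponent $1/2$ can be increased, possibly to values arbitrarily close to $1$.
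- Alon [1] proved that $\ell_{\mathcal X}(n)=O(n^{1-1/d}\log n)$ for every hereditary class of speed $2^{o(n^2)}$. Here $d$ depends on $\mathcal X$ and is unbounded over factorial classes.

To our knowledge these are the best general bounds. Alon [1, Section 3] posed two questions.

> **Question A.** Does every hereditary factorial class have labels of size $O(n^{1/2}\log n)$?
>
> **Question B.** For sufficiently small fixed $\varepsilon>0$, does every hereditary class of speed below $2^{n^{1+\varepsilon}}$ have labels of size $O(n^{2/3}\log n)$?

More is known for special families. Monotone factorial classes have $O(\log^2n)$-bit labels, and this is tight [5]. For *small* classes, those of speed $n!\,2^{O(n)}$, Bonnet, Duron, Sylvester and Zamaraev [4] obtained $O(\log^3 n)$ bits. Sylvester, Zamaraev and Zhukovskii [11] improved this to $O(\log^2n)$. For semialgebraic graphs in dimension $d$, Cardinal and Sharir [6] obtained $O(n^{1-2/(d+1)+\varepsilon})$ bits. Classes of speed $2^{\Omega(n^2)}$ were settled in [3].

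### New results

**Theorem 1.** *Every hereditary factorial graph class satisfies $\ell_{\mathcal X}(n)=O(\sqrt n\log n)$. Some hereditary factorial graph class satisfies $\ell_{\mathcal X}(n)=\Omega(\sqrt n\log n)$.*

Thus Question A has a positive answer, and the bound it proposes is optimal up to a constant factor.

The proofs work for every fixed arity $r\ge2$. An *$r$-ary relation* on $V$ is a map $G:V^r\to\{0,1\}$. An $r$-uniform hypergraph, or *$r$-graph*, is a symmetric relation that vanishes on tuples with a repeated entry. The definitions above carry over, with a decoder that receives $r$ labels.

**Theorem 2 (upper bound).** *Let $\mathcal X$ be a hereditary class of $r$-ary relations, let $n\geq 2$ with $\mathcal X_n\neq\emptyset$, and put $m=\lceil n^{1-1/r}\rceil$. Then*
$$\ell_{\mathcal X}(n)=O_r\big(\log|\mathcal X_m|+m\log m\big).$$

Call $g:[1,\infty)\to(0,\infty)$ *$r$-admissible* if $g(x)$ is nondecreasing and $g(x)/x^r$ is nonincreasing. Examples are $x(2+\log x)$ and $x^\alpha$ with $1\le\alpha\le r$.

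**Theorem 3 (lower bound).** *Let $c>1$ and let $g$ be $r$-admissible. There is a hereditary class $\mathcal X$ of $r$-graphs with*
$$|\mathcal X_n|\le n^{cn}\,2^{g(n)+O(n)}\qquad\text{and}\qquad \ell_{\mathcal X}(n)=\Omega\Big(\min\big\{n^{(r-1)(1-1/c)},\ g(n^{1-1/r})\big\}\Big).$$

These two bounds match.

**Corollary 4.** *Let $g$ be $r$-admissible, with $g(x)=\Omega(x\log x)$ and $g(x)=O(x^{r-\delta})$ for some $\delta>0$. Every hereditary class of $r$-graphs of speed $2^{O(g(n))}$ has labels of size $O(g(n^{1-1/r}))$, and some such class requires size $\Omega(g(n^{1-1/r}))$.*

*Proof.* The upper bound follows from Theorem 2, since $g(\lceil y\rceil)\le 2^rg(y)$ for $y\geq1$. For the lower bound, assume $\delta\le1$ and apply Theorem 3 with $c=r/\delta$. Then $n^{cn}=2^{O(g(n))}$ and $g(n^{1-1/r})=O(n^{(r-1)(1-1/c)})$. ∎

Theorem 1 is the case $r=2$, $g(x)=x(2+\log x)$.

For graphs of speed $2^{O(n^\alpha)}$ with $1<\alpha<2$, the worst-case label size is $\Theta(n^{\alpha/2})$. Hence **Question B has a positive answer, and the stated bound holds exactly for $\varepsilon\le1/3$**. The restriction to $g(x)=O(x^{2-\delta})$ is natural, because every hereditary graph class of speed $2^{o(n^2)}$ has speed $2^{O(n^{2-\delta})}$ for some $\delta>0$ [2].

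We also determine the optimal exponent inside the factorial range. It changes behaviour at speed $(n!)^2$.

**Theorem 5.** *Fix $c>1$ and consider the hereditary graph classes of speed at most $2^{O(n)}n^{cn}$.*

1. *If $c>2$, all of them have labels of size $O(\sqrt n\log n)$, and some require $\Omega(\sqrt n\log n)$.*
2. *If $c\le2$, all of them have labels of size $O(n^{1-1/c}\log^2n)$, and some require $\Omega(n^{1-1/c})$.*

The upper bound in part 2 is a routine extension of [4], and for $c<2$ its exponent also follows from [11]. The other three bounds are new.

Finally, every semialgebraic class of fixed dimension and description complexity is factorial, by Warren's theorem [12] (see [1, Section 3]). So is the class of orientation relations of planar point sets [8]. Theorem 2 therefore gives the following.

**Corollary 6.** *Every semialgebraic graph class, in any fixed dimension, has labels of size $O(\sqrt n\log n)$. Any $n$ points in the plane can be given labels of size $O(n^{2/3}\log n)$ such that the orientation of each triple is determined by its three labels.*

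The first statement improves the label size in [6] for every $d\ge3$, and by a polynomial factor for $d\ge4$. The scheme in [6] is computationally efficient, which we do not claim for ours.

### The method

Our proof of Theorem 2 resembles an argument of Bonnet, Duron, Sylvester and Zamaraev [4], which we use in Section 4.1. They fix a set of vertices and count the labeled induced subgraphs that extend it. A bound on the speed then limits the number of ways in which one further vertex can attach to the set, and this leads to short labels.

We apply an entropy bound to *two* further vertices. In a factorial class, the graph induced on $m\approx\sqrt n$ vertices carries $h=O(m\log m)$ bits, spread over $\binom m2$ pairs. So on average a pair carries $O(h/n)$ bits once the other pairs are known. Consequently there is a sample $S$ such that the adjacency of $u$ and $v$ can be predicted from $G[S,u]$ and $G[S,v]$ at an average cost of $O(h/n)$ bits. Each vertex $u$ stores $G[S,u]$ and corrections to its $n$ predictions, which takes $O(h)$ bits on average.

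To implement this we use three standard ideas: the chain rule for logarithmic loss (see [7, Chapter 9]), Shannon's random codebooks, and peeling as in labels for degenerate graphs [10].

For the lower bound we use the idea of Hatami and Hatami [9] that a small random family of graphs defeats all short decoders. The new ingredient is to draw the entire family from the subgraphs of a single random host. This greatly reduces the number of small induced subgraphs.

## 2. The upper bound

This section proves Theorem 2. Fix $\mathcal X$, $n$ and $m=\lceil n^{1-1/r}\rceil\le n$. We may assume $m\ge2r$, since otherwise $n$ is bounded in terms of $r$. Put
$$h=\log|\mathcal X_m|+m\log m,$$
and note that $h\ge\log n$.

### 2.1 Patterns and views

Let $G\in\mathcal X_n$ and $x=(x_1,\dots,x_k)\in[n]^k$, with repetitions allowed. The *pattern* $G[x]$ is the relation on $[k]$ given by
$$(i_1,\dots,i_r)\mapsto G(x_{i_1},\dots,x_{i_r}).$$
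We write $G[x,y]$ for the pattern of the concatenation of $x$ and $y$. If $y$ arises from $x$ by deleting or reordering specified positions, then $G[y]$ can be read off from $G[x]$.

Let $P_k$ be the set of all patterns $G[x]$ with $G\in\mathcal X_n$ and $x\in[n]^k$. If $k\le m$, the entries of $x$ lie in some $m$-element set. By heredity, $G[x]$ is then determined by a member of $\mathcal X_m$ and a map $[k]\to[m]$. Hence
$$|P_k|\le 2^h\qquad(k\le m).\tag{1}$$

For $u\in[n]^s$, let $u^{(j)}$ be $u$ with its $j$th entry deleted. For a sequence $C$ of vertices, define
$$\operatorname{view}_G(C;u)=\big(G[C,u^{(1)}],\dots,G[C,u^{(s)}]\big).$$

The lemma below involves a fixed base sequence $B$. For graphs, only the case where $s=2$ and $B$ is empty is needed.

### 2.2 Prediction

**Lemma 7.** *Let $s\ge2$ and $b,t\ge0$ satisfy $b+t+s\le m$. One can assign to each $\omega\in(P_{b+t+s-1})^s$ a probability distribution $Q(\cdot\mid\omega)$ on $P_{b+s}$ so that the following holds. For every $G\in\mathcal X_n$, every $B\in[n]^b$ and every nonempty $W\subseteq[n]$, there is $S\in W^t$ with*
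$$\frac1{|W|^s}\sum_{u\in W^s}\log\frac1{Q\big(G[B,u]\mid\operatorname{view}_G(B,S;u)\big)}\ \le\ \frac h{\binom{t+s}s}.$$

Note that $Q$ does not depend on $G$, $B$ or $W$.

*Proof.* Put $k=t+s$ and $M=\binom ks$, and list the $s$-subsets of $[k]$ as $I_1,\dots,I_M$. For $\pi\in P_{b+k}$, let $\pi_j\in P_{b+s}$ be its restriction to the positions $[b]\cup(b+I_j)$, taken in increasing order.

Let $\Pi$ be uniformly distributed on $P_{b+k}$. Whenever the conditioning event is possible, define
$$q_j(z\mid z_1,\dots,z_{j-1})=\Pr(\Pi_j=z\mid \Pi_1=z_1,\dots,\Pi_{j-1}=z_{j-1}).$$
For every $\pi\in P_{b+k}$, the chain rule and (1) give
$$\sum_{j=1}^M\log\frac1{q_j(\pi_j\mid\pi_1,\dots,\pi_{j-1})}=\log\frac1{\Pr(\Pi_j=\pi_j\text{ for all }j)}\le\log|P_{b+k}|\le h.\tag{2}$$

Given $S\in[n]^t$ and $u\in[n]^s$, let $x^j\in[n]^k$ have $u$ in the positions $I_j$ and $S$ in the other positions, both in order. Consider $\pi=G[B,x^j]$. Then $\pi_j=G[B,u]$. For $i<j$, the set $I_i$ omits some position of $I_j$. So $\pi_i$ can be read off from $\omega=\operatorname{view}_G(B,S;u)$, by a rule that depends only on $b,t,s,i,j$. We may therefore define
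$$Q_j(\cdot\mid\omega)=q_j(\cdot\mid\pi_1,\dots,\pi_{j-1}),\qquad Q=\frac1M\sum_{j=1}^MQ_j.$$
If $\omega$ never occurs as a view, define $Q(\cdot\mid\omega)$ arbitrarily.

Now fix $G,B,W$, and choose $(S,u)$ uniformly from $W^t\times W^s$. For each $j$, the sequence $x^j$ is uniform on $W^k$. Let $x$ be uniform on $W^k$ and put $\pi=G[B,x]$. By convexity of $-\log$ and by (2),
$$\begin{aligned}\mathbb E_{S,u}\log\frac1{Q(G[B,u]\mid\omega)}&\le\frac1M\sum_{j}\mathbb E_{S,u}\log\frac1{Q_j(G[B,u]\mid\omega)}\\&=\frac1M\,\mathbb E_x\sum_j\log\frac1{q_j(\pi_j\mid\pi_1,\dots,\pi_{j-1})}\le\frac hM.\end{aligned}$$
Some $S$ does at least as well as the average. ∎

### 2.3 Correction

The next lemma turns predictions into exact answers. Each answer can be recovered from its own query alone. This matters because the decoder sees only one tuple of labels.

**Lemma 8.** *Let $A$ and $\Sigma$ be finite sets, and let $Q_a$ be a probability distribution on $\Sigma$ for each $a\in A$. Let $\mathcal T$ be a nonempty family of partial functions from $A$ to $\Sigma$, each satisfying*
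$$\sum_{a\in\operatorname{dom}f}\log\frac1{Q_a(f(a))}\le L.$$
*Then there is a list of $R=\lceil2^L(1+\ln|\mathcal T|)\rceil$ functions $A\to\Sigma$ such that every $f\in\mathcal T$ is a restriction of a function in the list.*

*Proof.* Choose $R$ functions independently, drawing the value of each at each $a$ independently from $Q_a$. One such function extends a given $f\in\mathcal T$ with probability at least $2^{-L}$. The probability that some $f$ has no extension in the list is at most $|\mathcal T|\exp(-R2^{-L})<1$. ∎

### 2.4 The labeling scheme

**Parameters.** Put
$$K=4\,r!\,(4r)^r,\qquad J=\lfloor\log_4n\rfloor,\qquad t_i=\Big\lfloor\frac m{4r\,2^i}\Big\rfloor\quad(0\le i\le J),\qquad\tau=\sum_{i=0}^Jt_i\le\frac m{2r}.$$
For $1\le s\le r$ let $b_s=(r-s)\tau$. For $2\le s\le r$ we have
$$b_s+t_i+s\le(r-1)\tau+r\le m.$$
So Lemma 7 provides a predictor $Q_{s,i}$ for the parameters $b=b_s$, $t=t_i$ and $s$.

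**Choosing samples.** For each $G\in\mathcal X_n$ we construct sequences $B_r,B_{r-1},\dots,B_1$, where $B_s$ has length $b_s$. The sequence $B_r$ is empty.

Suppose $s\geq 2$ and $B_s$ has been chosen. We construct sets
$$[n]=W_{s,0}\supseteq W_{s,1}\supseteq\dots\supseteq W_{s,J+1},\qquad |W_{s,i}|\le4^{-i}n,$$
together with samples $S_{s,i}\in[n]^{t_i}$ for $0\le i\le J$.

Let $W=W_{s,i}$. If $W$ is empty, choose $S_{s,i}$ arbitrarily and let $W_{s,i+1}$ be empty. Otherwise take $S_{s,i}$ from Lemma 7 applied to $G$, $B_s$ and $W$. For $v\in W$ define
$$\operatorname{cost}_{s,i}(v)=\sum_{u\in W^s,\ u_1=v}\log\frac1{Q_{s,i}\big(G[B_s,u]\mid\operatorname{view}_G(B_s,S_{s,i};u)\big)}.$$
Since $\binom{t_i+s}s\ge(t_i+1)^s/s!$, the average cost over $v\in W$ is at most
$$\frac{|W|^{s-1}h}{\binom{t_i+s}s}\ \le\ s!\,(4r)^s\cdot\frac{n^{s-1}}{m^s}\cdot\frac{2^{is}}{4^{i(s-1)}}\cdot h\ \le\ \frac{Kh}4.$$
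In the last step, $m^s\ge n^{s-s/r}\ge n^{s-1}$ because $s\le r$, and $2^{is}\le4^{i(s-1)}$ because $s\ge2$.

Let $W_{s,i+1}$ consist of the vertices of $W$ whose cost exceeds $Kh$. Costs are nonnegative, so $|W_{s,i+1}|\le|W|/4$, as required. After the last stage, set
$$B_{s-1}=(B_s,S_{s,0},\dots,S_{s,J}).$$

The set $W_{s,J+1}$ is empty, because $4^{J+1}>n$. For each vertex $v$, let $i_s(v)\le J$ be the largest $i$ with $v\in W_{s,i}$. For this $i$ we have $\operatorname{cost}_{s,i}(v)\le Kh$.

**Choosing the lists.** Make the choices above once for every $G\in\mathcal X_n$. Fix $s$ and $i$. We apply Lemma 8 with
$$A=[n]^s\times(P_{b_s+t_i+s-1})^s,\qquad\Sigma=P_{b_s+s},\qquad Q_{(u,\omega)}=Q_{s,i}(\cdot\mid\omega).$$
For each pair $(G,v)$ with $i_s(v)=i$, let $f_{G,v}$ be the partial function
$$\big(u,\operatorname{view}_G(B_s,S_{s,i};u)\big)\ \longmapsto\ G[B_s,u]\qquad(u\in (W_{s,i})^s,\ u_1=v).$$
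It is well defined, since distinct $u$ give distinct arguments. The sum in Lemma 8 equals $\operatorname{cost}_{s,i}(v)\le Kh$. There are at most $n2^{n^r}$ pairs $(G,v)$.

We obtain a list $\Phi_{s,i}$ that contains an extension of every $f_{G,v}$. (If there are no such pairs, take the empty list.) An index into $\Phi_{s,i}$ takes at most $Kh+O_r(\log n)$ bits. The lists depend only on $\mathcal X$ and $n$, so they can be built into the decoder.

**Labels.** The label of a vertex $v$ of $G$ has the following fixed-length fields:

1. the name $v\in[n]$;
2. the pattern $G[B_1,v]$, given as an index into $P_{b_1+1}$;
3. for each $s=2,\dots,r$, the number $i=i_s(v)$ and the index of a function in $\Phi_{s,i}$ that extends the corresponding $f_{G,v}$.

By (1), the second field needs at most $\lceil h\rceil$ bits. The total length is $O_r(h+\log n)=O_r(h)$.

**Decoding.** We show by induction on $s=1,\dots,r$ that the labels of any vertices $u_1,\dots,u_s$ determine $G[B_s,u]$, where $u=(u_1,\dots,u_s)$.

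For $s=1$ this is the second field. Let $s\ge2$. The decoder reorders the vertices so that $i=i_s(u_1)$ is smallest among the numbers $i_s(u_j)$, and undoes this reordering at the end. The sets $W_{s,i}$ are nested, so $u\in (W_{s,i})^s$.

By induction, the decoder knows $G[B_{s-1},u^{(j)}]$ for every $j$. The sequence $(B_s,S_{s,i})$ occupies known positions of $B_{s-1}$. So the decoder knows $\omega=\operatorname{view}_G(B_s,S_{s,i};u)$. It also knows $u$ from the names. It takes the function of $\Phi_{s,i}$ indexed in the label of $u_1$ and evaluates it at $(u,\omega)$. The result is $f_{G,u_1}(u,\omega)=G[B_s,u]$, which completes the induction.

For $s=r$ the decoder obtains $G[u]$, and in particular $G(u_1,\dots,u_r)$. This proves Theorem 2. ∎

## 3. The lower bound

This section proves Theorem 3. For a positive integer $N$ put
$$\Delta_N=\min\big\{N^{(r-1)(1-1/c)},\ g(N^{1-1/r})\big\},\qquad p_N=\frac{\Delta_N}{N^{r-1}}.$$
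Then $p_N\le N^{-(r-1)/c}$. Also, $p_N$ is nonincreasing in $N$, because $g$ is $r$-admissible.

From now on $N$ ranges over the sufficiently large powers of two, and $m$ denotes an arbitrary positive integer. We write $e(F)$ for the number of edges of $F$.

### 3.1 A host with few small subgraphs

Put $a_m=c(m+1)/(r-1)$. Call an $r$-graph $F$ on $[m]$ *sparse* if $e(F)\le a_m$, and *dense* otherwise. For $m^{1-r}\le t\le1$, summing over all $r$-graphs on $[m]$ gives
$$\sum_Ft^{\,e(F)-a_m}=t^{-a_m}(1+t)^{\binom mr}\le m^{c(m+1)}\,2^{tm^r}.\tag{3}$$
Here we used $\binom mr\le m^r/2$ and $\exp(1/2)<2$. Each sparse $F$ contributes at least $1$ to the sum. Taking $t=m^{1-r}$, we get
$$\#\{\text{sparse }r\text{-graphs on }[m]\}\le m^{c(m+1)}2^m.\tag{4}$$

**Lemma 9.** *There is an $r$-graph $H_N$ on $[N]$ with more than $N\Delta_N/(2\,r!)$ edges that has the following property. For every $m\geq1$, the number of dense $r$-graphs on $[m]$ that are isomorphic to a subgraph of $H_N$, not necessarily induced, is at most*
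$$N^{-1}\,m^{c(m+1)}\,2^{2m+1+p_Nm^r}.\tag{5}$$

*Proof.* Include each edge independently with probability $p=p_N$. The number of edges is binomial, with mean $(1+o(1))N\Delta_N/r!\to\infty$. So the edge bound holds with probability $1-o(1)$.

Let $Z_m$ be the number to be bounded, and put $t=\max\{p,m^{1-r}\}$. We have $p^{a_m}\le N^{-(m+1)}$. Hence a given dense $F$ on $[m]$ occurs as a subgraph with probability at most
$$N^mp^{e(F)}\le N^{-1}p^{\,e(F)-a_m}\le N^{-1}t^{\,e(F)-a_m}.$$
By (3),
$$\mathbb EZ_m\le N^{-1}m^{c(m+1)}2^{m+pm^r}.$$
By Markov's inequality, $Z_m$ exceeds the bound (5) with probability at most $2^{-m-1}$. These probabilities sum to $1/2$. So all the requirements hold with probability at least $1/2-o(1)$. ∎

### 3.2 A small family that defeats all short decoders

**Lemma 10.** *There is a family $\mathcal M_N$ of at most $2^{\Delta_N+2}$ spanning subgraphs of $H_N$, including $H_N$, such that every labeling scheme for $\mathcal M_N$ uses more than $\Delta_N/(2\,r!)$ bits.*

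*Proof.* Put $L=\lfloor\Delta_N/(2\,r!)\rfloor$, so that $e(H_N)\ge NL+1$. A fixed decoder for $L$-bit labels represents at most $2^{NL}$ different $r$-graphs on $[N]$. It therefore represents a uniformly random spanning subgraph of $H_N$ with probability at most $1/2$.

There are $2^{2^{rL}}$ decoders. Choose $2^{rL}+1$ independent uniformly random spanning subgraphs. The probability that some decoder represents all of them is at most $1/2$. Fix a choice for which no decoder does, and add $H_N$. The resulting family has at most $2^{rL}+2\le2^{\Delta_N+2}$ members and needs at least $L+1$ bits. ∎

### 3.3 The class

Let $\mathcal Y$ be the hereditary closure of $\bigcup_N\mathcal M_N$. We bound $|\mathcal Y_m|$. Its sparse members are counted by (4). Each dense member is isomorphic to an induced subgraph of a member of some $\mathcal M_N$, and we distinguish two ranges of $N$.

*Case 1: $m\ge\max\{N^{1/c},N^{1-1/r}\}$.* Then $N\le m^c$ and $\Delta_N\le g(m)$. There are at most $m^c$ such values of $N$. Each contributes at most
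$$|\mathcal M_N|\,N^m\le2^{g(m)+2}\,m^{cm}$$
labeled $r$-graphs.

*Case 2: $m<\max\{N^{1/c},N^{1-1/r}\}$.* If $m<N^{1/c}$, then $p_Nm^r\le m$. If $m<y:=N^{1-1/r}$, then
$$p_N\le g(y)/y^r\le g(m)/m^r.$$
In both situations $p_Nm^r\le m+g(m)$. We now use (5) and the fact that $\sum_NN^{-1}\le1$. All these values of $N$ together contribute at most $m^{c(m+1)}2^{3m+1+g(m)}$ dense $r$-graphs.

Adding the three bounds gives
$$|\mathcal Y_m|\le m^{cm}\,2^{g(m)+O(m)}.$$

Let $\mathcal X$ consist of the members of $\mathcal Y$ with any number of isolated vertices added. This class is hereditary, and
$$|\mathcal X_m|\le\sum_{j=0}^m\binom mj|\mathcal Y_j|\le m^{cm}\,2^{g(m)+O(m)}.$$

For large $n$, let $N$ be the power of two with $n/2<N\le n$. By padding with isolated vertices, a labeling scheme for $\mathcal X_n$ gives one for $\mathcal M_N$. Since $p_N\ge p_n$, we have $\Delta_N\ge2^{1-r}\Delta_n$. Lemma 10 now gives
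$$\ell_{\mathcal X}(n)>\frac{\Delta_N}{2\,r!}\ge\frac{\Delta_n}{2^r\,r!}.$$
This proves Theorem 3. ∎

## 4. Inside the factorial range

In this section $r=2$.

### 4.1 Proof of Theorem 5

**Part 1.** The upper bound is Theorem 1. For the lower bound, choose $c'$ with $2<c'<c$. Apply Theorem 3 with $c'$ and $g(x)=(c-c')\,x(2+\log x)$. The resulting class has speed at most $2^{O(n)}n^{cn}$. Since $1-1/c'>1/2$, it requires $\Omega(\sqrt n\log n)$ bits.

**Part 2, lower bound.** Apply Theorem 3 with $g(x)=x$, and note that $n^{1-1/c}\le\sqrt n$.

**Part 2, upper bound.** The *neighborhood complexity* $\nu_G(k)$ is the maximum, over sets $U$ of $k$ vertices, of the number of distinct sets $N_G(v)\cap U$. We use the following form of Welzl's theorem [13], taken from [4, Theorem 4.3 of the arXiv version].

> Let $G$ be an $n$-vertex graph whose neighborhoods have VC dimension $d$. Suppose $\nu_G(k)\le f(k)$ for all $k\in[n]$, where $f$ is an increasing bijection of $[0,\infty)$. Then $G$ has a vertex order in which every neighborhood is a union of $O\big(\log n+d\sum_{j=1}^n1/f^{-1}(j/2)\big)$ intervals.

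Suppose $|\mathcal X_n|\le A^nn^{cn}$ for all $n$, where $A\ge1$. Let $G\in\mathcal X$, and let $U$ be a set of $k\ge2$ vertices. Suppose that $T$ vertices outside $U$ have pairwise distinct neighborhoods in $U$. Put $t=k\lceil\log k\rceil$, so that $k\le t\le k^2$.

Assume $T\ge2t$. Fix an order of $U$ and append an ordered choice of $t$ of these $T$ vertices. Distinct choices give distinct members of $\mathcal X_{k+t}$. Hence
$$(T/2)^t\le A^{2t}(2t)^{c(k+t)}.$$
Since $(2t)^{k/t}\le(2k^2)^{1/\log k}\le8$, we get $T\le2A^2(16t)^c$. This bound also holds when $T<2t$.

The vertices of $U$ contribute at most $k$ further neighborhoods. So $\nu_G(k)\le f(k)$, where $f(x)=A'(x\log(x+2))^c$ for a constant $A'$. In particular, the VC dimension is bounded.

For $y\ge1/2$ we have $f^{-1}(y)=\Omega\big(y^{1/c}/\log(y+2)\big)$. The quoted theorem therefore gives $O(n^{1-1/c}\log n)$ intervals per neighborhood. Each vertex stores its own position and the endpoints of its intervals, which takes $O(n^{1-1/c}\log^2n)$ bits. ∎

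### 4.2 A consequence for neighborhood complexity

For $0<\varepsilon<1$, Sylvester, Zamaraev and Zhukovskii [11] show that speed at most $(n!)^{1+\varepsilon}$ forces neighborhood complexity at most $k^{1+\varepsilon+o(1)}$. They construct classes of speed $O((n!)^{1+\varepsilon})$ with neighborhood complexity $\Omega(k^{1+\varepsilon^2/64})$, and leave the gap as an open problem. Our construction shows that their upper exponent is the correct one.

**Proposition 11.** *For $0<\varepsilon<1$ and every $\gamma<1+\varepsilon$, some hereditary class of speed $O((n!)^{1+\varepsilon})$ has neighborhood complexity $\Omega(k^\gamma)$.*

*Proof.* Choose $c$ with $\max\{1,\gamma\}<c<1+\varepsilon$. Run the construction of Section 3 with $g(x)=x$, so that $p=p_N=N^{-1/c}$. The speed is at most $2^{O(n)}n^{cn}=O((n!)^{1+\varepsilon})$.

Put $k_N=\lceil3p^{-1}\ln N\rceil=o(N)$. In the random host, two given vertices outside $[k_N]$ have the same neighborhood in $[k_N]$ with probability
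$$(1-2p(1-p))^{k_N}\le\exp(-pk_N)\le N^{-3}.$$
So in Lemma 9 we may also require all these $N-k_N$ neighborhoods to be distinct.

Given a large $k$, take the largest power of two $N$ with $k_N\le k$. Then $N=\Omega((k/\log k)^c)$, and so $\nu_{H_N}(k)\ge N-k_N=\Omega(k^\gamma)$. ∎
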